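\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\cdeg}{cdeg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }

\title{Plane Curves with Bounded Betti Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative Coolidge--Nagata theorem for irreducible curves of any genus and with any singularities. In characteristic zero, a plane curve with first Betti number $b$ is Cremona equivalent to a curve of degree at most $18b+66$, and linear growth in $b$ is optimal. A linear bound holds on every rational surface with $K^2>0$. On an arbitrary rational surface, Halphen curves are the only obstruction to a bound in terms of $b$ and the Picard number. We deduce a lower bound for the degree of the discriminant of a bivariate polynomial in terms of its Cremona degree. Finally, we construct a rational cuspidal curve of $\PP^1\times\PP^1$ which is not Cremona equivalent to a line.
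\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be an irreducible curve on a smooth projective rational surface $S$, over an algebraically closed field $\KK$ of characteristic zero. Two such curves are \emph{Cremona equivalent} if some birational map between the surfaces restricts to a birational map between the curves. The \emph{Cremona degree} $\cdeg(C)$ is the smallest degree of a plane curve equivalent to $C$. We write $g$ for the geometric genus of $C$ and $n_p$ for its number of branches at $p$, and we put
\[
b=b(C):=2g+\sum_{p\in C}(n_p-1).
\]
Over $\mathbb C$, this is the first Betti number of $C$. Cusps (unibranch singular points) do not contribute to it, however many or complicated they are. In particular, $b=0$ if and only if $C$ is rational and cuspidal.

The Coolidge--Nagata conjecture, proved by Koras and Palka \cite{KP}, states that a curve of $\PP^2$ with $b=0$ is Cremona equivalent to a line. Simon and Weimann \cite{SW} showed that polynomials with minimal discriminant define curves of $\PP^1\times\PP^1$ with $b=0$ and at most one singular point, and they asked whether the theorem extends to such curves. Both questions are instances of the following one.

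\begin{problem}
To what extent does the topology of $C$ bound its Cremona degree?
\end{problem}

\head{The case of plane curves.}
The degree of a plane curve is not bounded in terms of $b$, as the curves $y=x^d$ show. Our main result is that its Cremona degree is.

\begin{theorem}\label{tplane}
Every irreducible curve $C\subset\PP^2$ satisfies
\[
\cdeg(C)\le 18\,b(C)+66.
\]
For every $b\ge2$, there is an irreducible plane curve with $b(C)=b$ and $\cdeg(C)=3b-3$.
\end{theorem}

Thus the plane curves with a given Betti number form a bounded family up to Cremona transformations. We know of no earlier bound of this kind for $b>0$. For $b=0$ the theorem of \cite{KP} is more precise than ours; we neither use it nor recover it.

Theorem \ref{tplane} should be compared with the inequalities of Matsuoka--Sakai \cite{MS} and Orevkov \cite{Or} between the degree of a rational cuspidal curve and its largest multiplicity. A point of large multiplicity is what one needs to start lowering the degree. However, a Cremona transformation may increase $b$ enormously, so such inequalities cannot simply be iterated. In another direction, the curves of least degree in a Cremona class have been described by Calabri--Ciliberto \cite{CC} and Mella--Polastri \cite{MP}, after work of Kumar--Murthy \cite{KM} and Iitaka \cite{Ii}. These descriptions use the adjoint linear systems of the curve and not its topology.

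\head{Curves on rational surfaces.}
We call \emph{Halphen curve} an irreducible plane curve of degree $3m$ with nine, possibly infinitely near, points of multiplicity $m$. The upper bound of Theorem \ref{tplane} is the case $\rho=1$ of the following statement.

\begin{theorem}\label{tmain}
Let $C$ be an irreducible curve on a smooth projective rational surface $S$ of Picard number $\rho$.
\begin{enumerate}
\item If $K_S^2>0$, then $\cdeg(C)\le 18\,b+27\rho+39$.
\item For arbitrary $S$, either $C$ is Cremona equivalent to a Halphen curve, or
\[
\cdeg(C)\le 13\,(3b+3\rho+5)^2.
\]
\end{enumerate}
\end{theorem}

Part (1) covers all Hirzebruch and del Pezzo surfaces. Its hypothesis is sharp: on surfaces with $K_S^2=0$ there are curves with $b=2$ and arbitrarily large Cremona degree (Section \ref{sexamples}).

Part (2) combines the logarithmic Bogomolov--Miyaoka--Yau inequality with estimates in the style of Iitaka \cite{Ii}. The main new point is part (1), where one must also control the curves which are numerically close to a Halphen curve. For these we find an exceptional curve $E$ of a resolution of $(S,C)$ which meets a suitable anticanonical class positively. Since $E$ is contracted in $S$, it can be only mildly singular on the Halphen-like model. This forces $|2K+C+E|$ to be large, whereas the Bogomolov--Miyaoka--Yau inequality bounds its dimension in terms of $b$.

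\head{Bounds for the discriminant.}
Let $f\in\KK[x,y]$ be irreducible of degree $d_y\ge1$ in $y$, with discriminant $\Delta_y(f)\in\KK[x]$. By \cite{SW}, we have $\deg_x\Delta_y(f)\ge d_y-1$. When $f$ is monic, equality characterises coordinate polynomials, through the Abhyankar--Moh theorem \cite{AM}. We show that an irreducible polynomial which is close to equality, monic or not, is Cremona equivalent to one of small degree.

\begin{theorem}\label{tdisc}
Let $C$ be the curve defined by $f$. Then
\[
\deg_x\Delta_y(f)\ \ge\ d_y-1+\frac{\cdeg(C)-93}{18}.
\]
\end{theorem}

\head{Cuspidal curves on Hirzebruch surfaces.}
By Theorem \ref{tmain}, a rational cuspidal curve on a Hirzebruch surface $\FF_n$ has Cremona degree at most $93$. One cannot replace $93$ by $1$.

\begin{theorem}\label{tcounter}
There is a rational cuspidal curve in $\PP^1\times\PP^1$ with three cusps and Cremona degree $6$. There is a rational cuspidal curve in $\FF_1$ with one cusp and Cremona degree $6$.
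\end{theorem}

So the Coolidge--Nagata statement is false on these surfaces, although it holds up to a bounded family of Cremona classes. We do not decide whether a counterexample with a single cusp exists on $\PP^1\times\PP^1$ itself, which is the precise case raised in \cite[\S4.2]{SW}. Nor do we claim that the constant $18$ is optimal.

\head{Organisation of the paper.}
Section \ref{sadjoint} bounds the dimension of an adjoint linear system in terms of $b$. Section \ref{smodel} introduces a reduced model of the curve and relates its invariants to this system. Theorems \ref{tmain} and \ref{tdisc} are proved in Section \ref{sproof}. Section \ref{sexamples} contains the examples, and shows that the hypothesis on the characteristic is needed.

\section{An upper bound for the second adjoint system}\label{sadjoint}

All surfaces are smooth, projective and rational, so that Riemann--Roch reads $\chi(M)=1+\frac12M\cdot(M-K)$. We often use that $h^0(M)\le h^0(\varphi_*M)$ for a birational morphism $\varphi$. In this section we may assume that $\KK=\mathbb C$, and $e(\cdot)$ denotes the topological Euler characteristic.

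Let $V\to S$ be a sequence of blow-ups with centres over $C$, such that the reduced total transform $D$ of $C$ has simple normal crossings. We have $e(S)=\rho+2$ and $e(C)=2-b$. The dual graph of $D$ is connected, with first Betti number $b-2g$. Hence
\begin{equation}\label{euler}
e(V\setminus D)=b+\rho,\qquad p_a(D)=b-g.
\end{equation}

\head{The Bogomolov--Miyaoka--Yau inequality.}
We use the following results of Miyaoka \cite{Mi} and Langer \cite{La}; see \cite[Cor.\,2.5]{Pa}. If $D$ is a connected reduced curve with simple normal crossings and some positive multiple of $K_V+D$ is effective, then
\begin{equation}\label{bmy}
(K_V+D)^2\le 3\,e(V\setminus D)\qquad\text{and}\qquad \vol(K_V+D)\le 3\,e(V\setminus D)+3.
\end{equation}
Here $\vol$ is the square of the positive part of the Zariski decomposition. The term $+3$ allows for the case where $D$ contracts to a quotient singularity. By blowing up nodes, one sees that \eqref{bmy} also holds when $D$ is merely nodal.

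\head{A vanishing lemma.}
The next lemma comes from Fujita's description of the Zariski decomposition \cite[(6.20)]{Fu}. It is commonly combined with \eqref{bmy} in the study of cuspidal curves, see \cite{Or,KP}. We include a proof in the generality needed here.

\begin{lemma}\label{lvanish}
Let $D$ be a connected reduced nodal curve on a surface $V$, with $D$ and $K_V+D$ big. Suppose that $D\cdot A\ge2$ for every $(-1)$-curve $A$. Then $H^i(2K_V+D)=0$ for $i>0$.
\end{lemma}

\begin{proof}
Write $K=K_V$ and let $K+D=P+Z$ be the Zariski decomposition. A \emph{twig} is a chain $T_1,\dots,T_l$ of smooth rational components of $D$ with $T_1\cdot(D-T_1)=1$ and $T_j\cdot(D-T_j)=2$ for $j>1$. We have $(K+D)\cdot T_1=-1$ and $(K+D)\cdot T_j=0$ for $j>1$. By induction on $j$, every twig lies in $\Supp Z$. The same argument shows that $D$ is not a chain of smooth rational curves, since a big divisor is not negative definite. So the maximal twigs are disjoint. Let $T$ be their union. Its components have self-intersection at most $-2$, by the hypothesis on $(-1)$-curves.

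Let $B$ be the $\mathbb Q$-divisor supported on $T$ such that $K+D-B$ is orthogonal to all components of $T$. Write $[\,\cdot\,]$ for the determinant of minus the intersection matrix. Along a maximal twig, the coefficient of $T_j$ in $B$ is
\[
c_j=\frac{[T_{j+1},\dots,T_l]}{[T_1,\dots,T_l]}\in(0,1),\qquad\text{and}\qquad c_l\le\tfrac12.
\]
The divisor $Z-B$ is orthogonal to the components of $T$ and has nonnegative coefficients outside $T$. As $T$ is negative definite, $Z-B$ is effective.

We claim that $K+D-B$ is nef. Suppose that $(K+D-B)\cdot A<0$ for an irreducible curve $A$. Then $A\subset\Supp Z$ and $A\not\subset T$, so that $T+A$ is negative definite.

Assume first that $A\subset D$, and let $\beta=A\cdot(D-A)$. Then $2p_a(A)-2+\beta<B\cdot A\le\beta/2$, whence $p_a(A)=0$ and $1\le\beta\le3$. If $\beta=1$, then $A$ is a twig. If $\beta=2$, then $A$ meets a maximal twig and extends it. If $\beta=3$, then $A$ meets three maximal twigs, and $D=T+A$ is negative definite. All three cases are impossible.

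Assume now that $A\not\subset D$. Then $K\cdot A<0$, so $A$ is a $(-1)$-curve and $(D-B)\cdot A<1$. Hence $B\cdot A>1$. Let $(q_{ij})$ be the inverse of minus the intersection matrix of $T$, and let $a_j=A\cdot T_j$. The $q_{ij}$ are nonnegative, and $q_{jj}=[T_1,\dots,T_{j-1}]\,c_j\ge c_j$. Since $T+A$ is negative definite, we get
\[
B\cdot A=\sum_j c_ja_j\le\sum_{i,j}q_{ij}a_ia_j<1,
\]
a contradiction.

Thus $K+D-B=P+(Z-B)$ is nef and big. Its round-up is $K+D$, and the Kawamata--Viehweg vanishing theorem applies.
\end{proof}

\begin{proposition}\label{pupper}
If $K_S^2>0$, then $h^0(2K_V+D)\le g+2b+3\rho+2$.
\end{proposition}

\begin{proof}
We may assume that $2K_V+D$ is effective. Then so is $2K_S+C$. By Riemann--Roch $-K_S$ is big, so $C$ is big. Hence $D$ is big, and so is $2(K_V+D)=(2K_V+D)+D$.

Let us contract a $(-1)$-curve $A$ with $D\cdot A\le1$, if there is one. Either $A\not\subset D$ meets $D$ at most once, or $A\subset D$ meets $D-A$ once or twice. In both cases the image of $D$ is connected and nodal, with the same arithmetic genus, and $D$ and $K+D$ remain big. The number $h^0(2K+D)$ does not decrease, and the Euler characteristic of the complement of $D$ does not increase. After finitely many steps we reach a pair $(V_0,D_0)$ to which Lemma \ref{lvanish} applies. By \eqref{euler} and \eqref{bmy},
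\[
h^0(2K_V+D)\le\chi(2K_{V_0}+D_0)=(K_{V_0}+D_0)^2+2-p_a(D_0)\le 3(b+\rho)+2-(b-g).\qedhere
\]
\end{proof}

\section{Reduced models}\label{smodel}

Note first that $C$ is equivalent to at least one plane curve. Indeed, if a birational map $S\dashrightarrow\PP^2$ contracts $C$, then $C$ is reached from a point $p\in\PP^2$ by a finite chain of blow-ups. Composing with a quadratic transformation based at $p$ and two general points shortens this chain.

In this section, we assume that $C$ is not Cremona equivalent to a line.

\head{Reduction by elementary transformations.}
On $\FF_n$, we denote by $F$ a fibre and by $\Sigma$ a section with $\Sigma^2=-n$. The following model is classical. It is essentially Iitaka's $\sharp$-minimal model \cite{Ii,CC}.

\begin{lemma}\label{lmodel}
The curve $C$ is equivalent to a curve $C_Y$ on $Y=\PP^2$ or $Y=\FF_n$ of class
\[
C_Y\equiv-\tau K_Y+\lambda F,\qquad \tau\ge1,\quad\lambda\ge0,
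\]
whose largest multiplicity $m_1$ satisfies $m_1\le\tau$. Here $\tau,\lambda\in\mathbb Q$, and $\lambda=0$ if $Y=\PP^2$. Moreover,
\[
\cdeg(C)\le4\tau+2\lambda-m_1.
\]
\end{lemma}

\begin{proof}
Among the models of $C$ on Hirzebruch surfaces, choose one with $\sigma:=C_Y\cdot F$ minimal, and then with $p_a(C_Y)$ minimal. Fibres and sections are equivalent to a line, so $\sigma\ge2$. Put $\tau=\sigma/2$ and define $\lambda$ by the formula of the statement. An elementary transformation centred at a point of multiplicity $m$ preserves $\tau$, adds $\tau-m$ to $\lambda$, and adds $(\sigma-1)(\tau-m)$ to $p_a(C_Y)$. Hence $m_1\le\tau$. We also have
\[
0\le C_Y\cdot\Sigma=\lambda-(n-2)\tau .
\]
This gives $\lambda\ge0$ if $n\ge2$. If $n=0$, the second ruling has degree $\sigma+\lambda$ on $C_Y$, so again $\lambda\ge0$.

If $n=1$ and $\lambda<0$, we contract $\Sigma$. We get a plane curve of degree $d=3\tau+\lambda$. Projection from a point of multiplicity $m$ has degree $d-m\ge\sigma$, so $m\le\tau+\lambda<d/3$. In this case we replace $(Y,\tau,\lambda)$ by $(\PP^2,d/3,0)$.

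It remains to bound $\cdeg(C)$. On $\PP^2$ or $\FF_1$ we directly obtain a plane model of degree $3\tau+\lambda$. From $\FF_0$, an elementary transformation at a point of multiplicity $m_1$ leads to $\FF_1$, hence to a plane model of degree $4\tau+\lambda-m_1$. From $\FF_n$ with $n\ge2$, we reach $\FF_1$ by $n-1$ elementary transformations centred off the negative section. If the first centre has multiplicity $m$, the resulting plane model has degree at most
\[
3\tau+\lambda+(n-1)\tau-m=4\tau+2\lambda-C_Y\cdot\Sigma-m.
\]
Either we can take $m=m_1$, or a point of multiplicity $m_1$ lies on $\Sigma$ and $C_Y\cdot\Sigma\ge m_1$.
\end{proof}

\head{The isotropic anticanonical class.}
Let $X$ be a surface dominating both $V$ and $Y$. From now on, $C$ also denotes the strict transform of our curve on $X$, which is smooth. Divisor classes are identified with their pull-backs to $X$.

Factor $X\to Y$ into blow-ups at points $p_1,p_2,\dots$, ordered so that the multiplicities of the curve satisfy $m_1\ge m_2\ge\cdots$. Let $\cE_i$ be the total transform of the $i$-th exceptional curve, and let $r$ be the last index with $m_r\ge1$. Put $\nu=K_Y^2\in\{8,9\}$. After blowing up more points of $C$, we may assume that $r>\nu$.

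Let $X'$ be the blow-up of $Y$ at $p_1,\dots,p_\nu$, and let $C'$ be the image of $C$ in $X'$. The class
\[
N:=-K_{X'}
\]
satisfies $N^2=K_X\cdot N=0$. With $u_i:=\tau-m_i\ge0$, we have
\begin{equation}\label{class}
C'\equiv\tau N+W,\qquad W:=\lambda F+\sum_{i\le\nu}u_i\cE_i.
\end{equation}
We attach four nonnegative integers to this situation:
\[
k:=N\cdot C'=2\lambda+\sum_{i\le\nu}u_i,\qquad t:=m_\nu,\qquad s:=m_{\nu+1},\qquad w:=\sum_{\nu<i\le r}(m_i-1).
\]
They satisfy $1\le s\le t\le\tau$ and $s\le w+1$. The integer $k$ measures how far $C'$ is from being a multiple of $N$.

\begin{lemma}\label{lnum}
We have
\begin{gather}
\cdeg(C)\le3\tau+k,\qquad \cdeg(C)\le3(t+k),\label{deg}\\
(\tau+t-1)\,k\le b+sw.\label{genus}
\end{gather}
If $k=0$, then $C$ is Cremona equivalent to a Halphen curve.
\end{lemma}

\begin{proof}
By Lemma \ref{lmodel}, we have $\cdeg(C)\le3\tau+2\lambda+u_1\le3\tau+k-u_\nu=3t+2u_\nu+k$. Since $0\le u_\nu\le k$, this proves \eqref{deg}.

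As $u_i\le\tau-t$ for $i\le\nu$, relation \eqref{class} gives $C'^2=2\tau k-\sum_{i\le\nu}u_i^2\ge(\tau+t)k$. The genus formula gives
\[
C'^2-k=2g-2+\sum_{i>\nu}m_i(m_i-1)\le b+sw,
\]
and \eqref{genus} follows.

If $k=0$, then $\lambda=0$, $\tau=m_1$ is an integer and $C'\equiv-\tau K_{X'}$. It suffices to see that $X'$ dominates $\PP^2$. This is clear if $Y$ is $\PP^2$ or $\FF_1$. Otherwise, $C_Y\cdot\Sigma=(2-n)\tau$ shows that either $n=0$, or $n=2$ and $p_1\notin\Sigma$. In both cases the blow-up of $p_1$ dominates $\FF_1$.
\end{proof}

\head{Lower bounds for the adjoint system.}
We consider the class
\[
L:=K_X+C-\sum_{i>r}\cE_i=C'-N-\sum_{\nu<i\le r}(m_i-1)\,\cE_i .
\]
It satisfies
\begin{equation}\label{L}
L\cdot C=2g-2,\qquad L\cdot K_X=w-k.
\end{equation}

\begin{lemma}\label{llower}
Suppose that $\tau>1$. Then
\[
h^0(2K_V+D)\ge h^0(K_X+L)\ge g+w-k.
\]
If $E$ is an irreducible curve contracted by $X\to S$, then
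\[
h^0(2K_V+D)\ge g+w-k+L\cdot E-1.
\]
\end{lemma}

\begin{proof}
Let $R$ be $0$ or $E$. The image of $C+R$ in $V$ is a reduced subcurve of $D$, so
\[
h^0(K_X+L+R)\le h^0(2K_X+C+R)\le h^0(2K_V+D).
\]
Let $H$ be the class of a fibre or of a line of $Y$. It is nef and $H\cdot L=(\tau-1)(-K_Y\cdot H)>0$. Hence $h^2(K_X+L+R)=h^0(-L-R)=0$, and $h^0(K_X+L+R)\ge\chi(K_X+L+R)$. By \eqref{L}, we have $L^2=w-k+2g-2$ and $\chi(K_X+L)=g+w-k$. Since $E$ is smooth and rational, $\chi(K_X+L+E)=\chi(K_X+L)+L\cdot E-1$.
\end{proof}

\section{Bounds for the Cremona degree. Proof of Theorems \ref{tmain} and \ref{tdisc}}\label{sproof}

We keep the notation and the assumption of Section \ref{smodel}; Theorem \ref{tmain} is trivial if $C$ is equivalent to a line. The first inequality of Lemma \ref{llower} will bound $k$ and $w$. It says nothing about $t$ when $k=0$, and it gives only a quadratic bound when $k$ is small. This is where the exceptional curves of $X\to S$ are needed.

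\subsection{Curves close to a Halphen curve}

\begin{lemma}\label{lE}
Suppose that $K_S^2>0$ and $k<t$. Then some irreducible curve $E$ contracted by $X\to S$ satisfies $N\cdot E\ge1$.
\end{lemma}

\begin{proof}
We first show that $N$ is nef. Let $\Gamma\subset X'$ be an irreducible curve with $N\cdot\Gamma<0$. Then $\Gamma\ne C'$ because $k\ge0$. By Riemann--Roch $N$ is effective, so $\Gamma$ is a component of an anticanonical divisor. In particular $F\cdot\Gamma\le F\cdot N=2$ if $Y=\FF_n$.

If $\Gamma$ is contracted in $Y$, then $\cE_i\cdot\Gamma\le1$ for all $i\le\nu$. Otherwise its image $\Gamma_Y$ is a component of an anticanonical divisor of $Y$, so that $p_a(\Gamma_Y)\le h^0(K_Y+\Gamma_Y)\le1$. Then the multiplicities $\cE_i\cdot\Gamma$ are at most $1$, except possibly for one of them which equals $2$. In both cases
\[
W\cdot\Gamma\le2\lambda+\sum_{i\le\nu}u_i+(\tau-t)=k+\tau-t<\tau .
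\]
By \eqref{class} we get $C'\cdot\Gamma<0$, which is absurd. So $N$ is nef.

If the lemma were false, $N$ would be orthogonal to all curves contracted by $X\to S$. It would then be the pull-back of a nonzero class $N_S$ with $N_S^2=K_S\cdot N_S=0$. Since $K_S^2>0$, this contradicts the Hodge index theorem.
\end{proof}

We fix such a curve $E$, and we put $a:=N\cdot E\ge1$. Since $a\ne0$, the image $E'$ of $E$ in $X'$ is a curve. For $i>\nu$, its multiplicity at $p_i$ is $\mu_i:=E\cdot\cE_i\ge0$. We have no control on the degree of $E'$. Nevertheless, its singularities are bounded in terms of $a$.

\begin{lemma}\label{lmult}
Let $I$ be the set of indices $i>\nu$ with $\mu_i\ge2$. Then $\sum_{i\in I}(\mu_i-1)\le a$.
\end{lemma}

\begin{proof}
We may assume that $I$ is not empty. Then $E'$ is singular, so $h^0(K_{X'}+E')\ge p_a(E')\ge1$. The class $K_{X'}+E'$ is nonzero, as its product with $N$ is $a$. Hence $-K_{X'}-E'$ is not effective.

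Put $K_I=K_{X'}+\sum_{i\in I}\cE_i$ and $M=K_X+K_I+E$. Pushing forward to $X'$, we get
\[
h^2(M)=h^0(-K_I-E)\le h^0(-K_{X'}-E')=0.
\]
Pushing forward to $S$, where $E$ is contracted, we get
\[
h^0(M)\le h^0(2K_X+E)\le h^0(2K_S)=0.
\]
Therefore $\chi(M)\le0$. On the other hand, $K_X\cdot K_I=K_I^2=-|I|$ and $E\cdot(E+K_X)=-2$, so
\[
\chi(M)=K_I^2+K_I\cdot E=\sum_{i\in I}(\mu_i-1)-a.\qedhere
\]
\end{proof}

\begin{proposition}\label{pkey}
Suppose that $K_S^2>0$ and $\tau>1$, and let $v=2b+3\rho+2$. Then
\[
w\le v+k\qquad\text{and}\qquad t\le v+k+s+1.
\]
\end{proposition}

\begin{proof}
Proposition \ref{pupper} says that $h^0(2K_V+D)\le g+v$, so the first inequality follows from Lemma \ref{llower}. The second one is trivial if $k\ge t$. Suppose that $k<t$, and let $E$ be as above.

We have $C'\cdot E\ge ta$. Indeed, if $E'$ is not contracted in $Y$, then $W\cdot E\ge0$ and $C'\cdot E\ge\tau a$ by \eqref{class}. If $E'$ is contracted in $Y$, then it is a $(-1)$-curve because $K_{X'}\cdot E'<0$. So its class is $\cE_j$ for some $j\le\nu$, whence $a=1$ and $C'\cdot E=m_j\ge t$.

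By Lemma \ref{lmult},
\[
\sum_{\nu<i\le r}(m_i-1)\mu_i\le w+(s-1)\sum_{i\in I}(\mu_i-1)\le w+(s-1)a.
\]
It follows that
\[
L\cdot E\ge ta-a-w-(s-1)a=(t-s)a-w\ge t-s-w.
\]
Lemma \ref{llower} now gives $g+v\ge g-k+t-s-1$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{tmain}}

Both parts begin with the same reduction.

\begin{lemma}\label{lred}
Let $v\ge2b+5$ be an integer. Suppose that $\tau<2$ or $w\le v+k$. Then either $\cdeg(C)\le9v$, or else $\tau>2v$ and $k\le v$.
\end{lemma}

\begin{proof}
If $\tau<2$, then $t=s=1$ and $w=0$. By \eqref{genus} we have $k\le b$, and \eqref{deg} gives $\cdeg(C)\le b+6\le9v$.

Let $\tau\ge2$. By \eqref{genus}, we have $(\tau+t-1)k\le b+t(v+k)$. Hence $(\tau-1)k\le b+\tau v$, that is,
\[
k\le v+\frac{v+b}{\tau-1}.
\]
In particular $k\le3v$. If $\tau\le2v$, then \eqref{deg} gives $\cdeg(C)\le9v$. If $\tau>2v$, then the fraction is smaller than $1$, and $k\le v$ because $k$ is an integer.
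\end{proof}

\head{Proof of part (1).}
Let $v=2b+3\rho+2$. We must show that $\cdeg(C)\le9v+21$. By Proposition \ref{pkey} and Lemma \ref{lred}, we may assume that $\tau>2v$ and $k\le v$. Then $b+k<\tau$, and \eqref{genus} gives $(\tau+t)(k-1)\le sw$. Therefore
\[
2t(k-1)\le sw,
\]
the case $k=0$ being obvious. Put $z=v+k+1$. By Proposition \ref{pkey}, we have $s\le w+1\le z$ and $t\le z+s\le2z$. We claim that
\[
t+4(k-1)\le t+\frac{2sz}{t}\le3z.
\]
The first inequality follows from the previous display. If $t\le z$, the second one follows from $s\le t$. If $z\le t\le2z$, it follows from $s\le z$ and $(t-z)(t-2z)\le0$. Substituting the value of $z$, we obtain $t+k\le3v+7$. By \eqref{deg},
\[
\cdeg(C)\le9v+21=18b+27\rho+39.
\]
This proves part (1), and the upper bound of Theorem \ref{tplane}. \qed

\head{Proof of part (2).}
Let now $v=3b+3\rho+5\ge8$. We check that $w\le v+k$ when $\tau>1$. We may assume that $w>k$. By Lemma \ref{llower}, the classes $K_X+L$ and $2K_V+D$ are effective. Pushing forward to the blow-up of $p_1,\dots,p_r$ and pulling back, we see that $2L-C$ is effective. So $2L$ is effective, and its Zariski decomposition gives $L^2\le\vol(L)$. By \eqref{euler} and \eqref{bmy},
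\[
w-k+2g-2=L^2\le\vol(L)\le\vol(K_V+D)\le3(b+\rho)+3,
\]
whence $w\le v+k$.

By Lemma \ref{lred}, we may assume that $\tau>2v$ and $k\le v$. Then $w\le2v$ and $s\le2v+1$. If $k=0$, then $C$ is equivalent to a Halphen curve by Lemma \ref{lnum}. If $k\ge1$, then \eqref{genus} gives $\tau\le b+2v(2v+1)$, and
\[
\cdeg(C)\le3\tau+k\le12v^2+8v\le13v^2.
\]
This proves part (2). \qed

\subsection{Proof of Theorem \ref{tdisc}}

Let $C\subset\PP^1\times\PP^1$ be the closure of the curve $f=0$. For $\alpha\in\PP^1$, let $n_\alpha$ be the number of branches of $C$ over $x=\alpha$, and let $\delta_\alpha$ be the sum of the delta invariants of $C$ at the points over $x=\alpha$. By \cite[Prop.\,2.3]{SW}, the discriminant vanishes at $\alpha\ne\infty$ to order $d_y-n_\alpha+2\delta_\alpha$. The Riemann--Hurwitz formula reads $\sum_{\alpha\in\PP^1}(d_y-n_\alpha)=2g-2+2d_y$. Hence
\[
\deg_x\Delta_y(f)-(d_y-1)=2g+(n_\infty-1)+2\sum_{\alpha\ne\infty}\delta_\alpha .
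\]
The delta invariant at a point $p$ is at least $n_p-1$, so the right-hand side is at least $b(C)$. Theorem \ref{tmain} with $\rho=2$ gives $\cdeg(C)\le18\,b(C)+93$, and the result follows. \qed

\section{Examples. Proof of Theorem \ref{tcounter} and sharpness of the bounds}\label{sexamples}

Our lower bounds for the Cremona degree rest on a classical remark.

\begin{lemma}\label{ladj}
Let $C$ be a smooth irreducible curve on a surface $X$, and let $m\ge1$. If $C+mK_X$ is effective, then $\cdeg(C)\ge3m$.
\end{lemma}

\begin{proof}
Since $C$ is smooth, the hypothesis is preserved by blow-ups. So we may assume that $X$ dominates a given plane model, of degree $d$. Pushing forward gives $d-3m\ge0$.
\end{proof}

\head{Halphen curves with one singular point.}
Let $\Gamma$ be a smooth plane cubic, with a flex as origin, and let $p\in\Gamma$ be a point of order $9m$. Let $X$ be obtained by blowing up nine times at $p$ along $\Gamma$. The strict transform of $\Gamma$ is anticanonical, and its normal bundle has order $m$. Hence $|-mK_X|$ is a base point free pencil whose general member $C$ is smooth and irreducible of genus one; see \cite[\S2]{CD}.

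The curve $C$ is disjoint from the first eight exceptional curves, and meets the last one transversally at $m$ points. Its image in $\PP^2$ therefore has degree $3m$ and Betti number $b=m+1$. By Lemma \ref{ladj}, its Cremona degree is $3m=3b-3$. This completes the proof of Theorem \ref{tplane}.

On $X$ itself, we have $K_X^2=0$, $\rho=10$ and $b(C)=2$. So the hypothesis of Theorem \ref{tmain}\,(1) cannot be weakened to $K_S^2\ge0$, and the exception in part (2) is necessary.

\head{A cuspidal curve of bidegree $(4,4)$.}
Let $\xi_1,\xi_2\in\KK$ satisfy
\begin{equation}\label{xi}
\xi_1\xi_2=-\frac2{27},\qquad(\xi_1+\xi_2)^2=-\frac1{27}.
\end{equation}
They are distinct and irrational. Consider the rational functions of degree $4$
\[
\phi_j(\theta)=\theta\;\frac{1+(\xi_j+\frac13)(\theta^3-1)}{1+(\xi_j+\frac23)(\theta^3-1)},\qquad j=1,2.
\]
They fix $0$, $1$ and $\infty$, and they commute with multiplication by a primitive cube root of unity $\omega$. Let $C\subset\PP^1\times\PP^1$ be the image of $(\phi_1,\phi_2)$.

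The degree of $\KK(\theta)$ over $\KK(\phi_1,\phi_2)$ divides $4$. If it were $4$, then $\phi_1$ and $\phi_2$ would differ by a M\"obius transformation fixing $0,1,\infty$, and so would be equal. If it were $2$, the corresponding involution would commute with $\theta\mapsto\omega\theta$, and so would be $\theta\mapsto-\theta$. This is impossible since $\phi_1$ has a simple zero at $0$. So the parametrisation is birational, and $C$ has bidegree $(4,4)$ and arithmetic genus $9$.

Near $\theta=1$, put $\theta=\exp(\zeta/3)$. Expanding the logarithm gives
\[
U_j:=\frac3{\xi_j}\log\phi_j=\zeta^2+\alpha(\xi_j)\zeta^3+\beta(\xi_j)\zeta^4+\gamma(\xi_j)\zeta^5+O(\zeta^6),
\]
where
\[
\alpha=-\xi+\frac2{27\xi},\qquad\beta=\xi^2-\frac5{36},\qquad\gamma=-\xi^3+\frac{7\xi}{36}-\frac1{162\xi}.
\]
The first relation in \eqref{xi} gives $\alpha(\xi_1)=\alpha(\xi_2)$. The function
\[
\gamma-2\alpha\beta=\xi^3-\frac{25\xi}{108}+\frac7{486\xi}
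\]
also takes the same value at $\xi_1$ and $\xi_2$, since its divided difference is
\[
(\xi_1+\xi_2)^2-\xi_1\xi_2-\frac{25}{108}-\frac{7}{486\,\xi_1\xi_2}=\frac{-4+8-25+21}{108}=0.
\]
Hence, in the formal coordinates $U_1$ and $U_2-U_1-(\beta(\xi_2)-\beta(\xi_1))U_1^2$, the branch at $\theta=1$ has orders $2$ and at least $6$. Its delta invariant is therefore at least $3$. By symmetry, the same holds at $\theta=\omega$ and $\theta=\omega^2$. These three branches exhaust the arithmetic genus. So the singularities of $C$ are exactly three cusps of type $y^2=x^7$.

On the minimal resolution of $C$ we blow up only double points, so $C+2K\sim0$. By Lemma \ref{ladj}, we have $\cdeg(C)\ge6$. Projecting the quadric $\PP^1\times\PP^1\subset\PP^3$ from a cusp gives a plane sextic, so $\cdeg(C)=6$.

\head{A unicuspidal curve on $\FF_1$.}
There is an irreducible plane sextic whose singularities are a node and a cusp of type $y^2=x^{19}$, that is, $A_1+A_{18}$ \cite{Ya,ACC}. Blowing up the node gives a rational curve on $\FF_1$ whose only singularity is this cusp. Again $C+2K\sim0$ on the minimal resolution, so its Cremona degree is $6$. This completes the proof of Theorem \ref{tcounter}. \qed

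\begin{remark}
Theorem \ref{tplane} fails in every odd characteristic. If $q\ge5$ is a power of the characteristic, the projective plane curve $y^q=x^{q+1}+x^2$ is rational, and its singular points are $q$ cusps of multiplicity two. So $b=0$. On the other hand, Lemma \ref{ladj} applies with $m=\lfloor(q+1)/3\rfloor$, and the Cremona degree is at least $q-1$.
\end{remark}

\end{document}
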